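\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\het}{ht}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\PD}{\mathsf{P}}
\newcommand{\RG}{\mathsf{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\uu}{\mathbf{u}}
\setlist[enumerate,1]{label=(\roman*)}

\begin{document}

\title{The growth of optimal Stillman bounds in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

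\begin{abstract}
Let $\PD(n,d)$ be the largest projective dimension of a polynomial ring modulo $n$ forms of degree at most $d$. Ananyan and Hochster proved that $\PD(n,d)$ is finite and conjectured that it is $O(n^d)$ for fixed $d$. Caviglia, Liang and Meng bounded it by an expression with $d^2+d-2$ Knuth arrows.

We show that $2\uparrow^{d-1}(n-6)\le \PD(n,d)\le 2\uparrow^{d-1}(n+3)$ for $d\geq 3$ over every field. For quadrics, $\PD(n,2)$ is exponential in $n$, and equals $2^{(1+o(1))n}$ in characteristic zero. Thus the conjecture fails in every degree $d\geq2$, and no Stillman bound is primitive recursive. Over an algebraically closed field, the largest regularity of a prime ideal of multiplicity at most $e$ is $2\uparrow^{\Theta(e)}3$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $K$. Let $\PD(n,d)$ and $\RG(n,d)$ be the suprema of $\pd(R/I)$ and $\reg(R/I)$, where $R=K[x_1,\dots,x_N]$, the number $N$ is arbitrary, and $I$ is generated by at most $n$ forms of positive degree at most $d$. Stillman \cite{PS} asked whether $\PD(n,d)$ is finite. Ananyan and Hochster \cite{AH1} proved that it is, by placing the generators in a subalgebra generated by a regular sequence of bounded length. Other proofs appear in \cite{DLL} and \cite{ESS}.

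The known estimates for $\PD(n,d)$ are far apart; see the recent account in \cite{GMM}. For quadrics, $\PD(n,2)\le 2^{n+1}(n-2)+4$ when $n\geq2$ \cite[Theorem 1.11]{AH2}. The only explicit bound for all degrees is due to Caviglia, Liang and Meng \cite[Theorem A]{CLM}: if there are at most $\sigma\geq2$ generators in each degree, then
\[
\pd(R/I)\le (d+1)\uparrow^{d^2+d-2}(d+1)^\sigma .
\]
The lower bounds of \cite{Mc} and \cite{Beder} are polynomial in $n$ for fixed $d$, and at most $d^{O(d)}$ for three generators. Ananyan and Hochster conjectured that $\PD(n,d)\le C_dn^d$, and that $\pd(R/I)\le h(n-h+1)$ if $I$ has height $h$ and is generated by $n$ quadrics \cite[Conjecture 11.4]{AH2}. The latter holds for $h\le2$, and a linear bound is known for $h=3$ \cite{GMM}.

In this paper we determine $\PD(n,d)$, for all $d\geq3$, up to a bounded shift of $n$.

\begin{headthm}[See Theorems \ref{upper} and \ref{lower}]\label{A}
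Let $K$ be any field, $d\geq3$ and $n\geq 6$. Then
\begin{align*}
2\uparrow^{d-1}(n-6)&\le \PD(n,d)\le 2\uparrow^{d-1}(n+3),\\
2\uparrow^{d-1}(n-6)&\le \RG(n,d)\le 2\uparrow^{d-1}(n+5).
\end{align*}
The upper bounds hold for all $n\geq1$. If $d\geq10$, the lower bounds hold for all $n\geq3$, with $n-1$ in place of $n-6$.
\end{headthm}

For example, the optimal bound for $n$ cubics is a tower of twos of height $n+O(1)$. The next theorem treats quadrics and ideals with three generators. Its first part disproves both conjectures above.

\begin{headthm}\label{B}
The following bounds hold.
\begin{enumerate}
\item (See Proposition \ref{quadrics}) Over any field, $\PD(n,2)>2^{n/4}$ for $n\geq3$.
\item (See Theorem \ref{base2}) In characteristic zero, $\PD(n,2)=2^{(1+o(1))n}$.
\item (See Theorem \ref{three}) Over any field, $2\uparrow^{d-9}3\le\PD(3,d)\le 2\uparrow^{d-1}6$ for $d\geq11$. In particular, $\PD(3,d)$ has no primitive recursive upper bound.
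\end{enumerate}
\end{headthm}

Eisenbud and Goto \cite{EG} conjectured that the regularity of a nondegenerate homogeneous prime is at most its multiplicity $e$ minus its height plus one. McCullough and Peeva \cite{MP} showed that no polynomial in $e$ is a bound. A bound in terms of $e$ alone exists by \cite{CCMPV}. The best explicit one was $(e^2)\uparrow^{e^4-1}(e+2)$, from \cite[Theorem C]{CLM}; see \cite{CH}. We find the correct number of arrows up to a constant factor.

\begin{headthm}[See Theorem \ref{primes}]\label{C}
Let $K$ be algebraically closed. Every nondegenerate homogeneous prime $P$ of multiplicity at most $e$, where $e\geq3$, satisfies
\[
\reg(R/P),\ \pd(R/P)\le 2\uparrow^{e+1}3 .
\]
For each $e\geq2400$ there is such a prime, of height $3$, for which both invariants are at least $2\uparrow^{\lfloor e/200\rfloor-10}3$.
\end{headthm}

The lower bounds rest on an idea behind the examples of \cite{Mc} and \cite{Beder}: a single equation $\sum x_ig_i$ can force all the $g_i$ to annihilate a socle element. Our new observation is that this can be iterated, with the variables of the $g_i$ as the next coefficients $x_i$. The simplest instance is the list
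\[
x^2;\qquad xy_1^2,\ xy_2^2;\qquad y_1z_1^2+y_2z_2^2,\ y_1z_3^2+y_2z_4^2;\qquad\dots
\]
in which each pair of cubics doubles the number of new variables, while the product of all variables remains a nonzero socle element. In general, one more generator of degree $d+1$ can carry a whole example of degree $d$. This gives Ackermann's recursion.

The upper bounds follow the decomposition strategy of \cite{AH1}, made quantitative in \cite{CLM}. We replace its strength thresholds by linear ones, using the Taylor expansion argument of Kazhdan, Lampert and Polishchuk \cite{KLP}. A criterion for regular sequences adapted to a flag then gives the exact height $n+O(1)$.

Two gaps remain. We do not determine the exact shift in Theorem \ref{A}, and in positive characteristic we only place the exponential growth rate of $\PD(n,2)$ between $2^{1/4}$ and $2$.

Section 2 fixes notation. Section 3 contains the reduction steps, and Section 4 derives the upper bound from them. Section 5 proves the lower bound. Section 6 treats quadrics in characteristic zero, Section 7 treats three generators, and Section 8 treats prime ideals.

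\section{Notation}

\begin{notations}
\begin{enumerate}
\item A \emph{graded space} $V\subset R$ is a finite-dimensional vector space spanned by forms of positive degree. Its \emph{degree} is the largest of these degrees.
\item For a form $F$, let $\DD F$ be the span of its partial derivatives, and put $\rho(F)=\het(\DD F)R$. The unit ideal has infinite height.
\item We write $E_k(m)=2\uparrow^km$. Thus $E_1(m)=2^m$, $E_k(0)=1$, and $E_{k+1}(m+1)=E_k(E_{k+1}(m))$.
\end{enumerate}
\end{notations}

The function $E_k(m)$ is nondecreasing in both variables. We have $E_k(2)=4$, $E_{k+1}(3)=E_k(4)$ and $E_k(m+1)\geq2E_k(m)$. Hence
\begin{equation}\label{double}
2^yE_k(y)\le E_k(2y).
\end{equation}
For $k\geq2$ we also have $E_k(m+1)\geq 2^{E_k(m)}$ and $E_k(4)\geq 2^{k+14}$.

\begin{lemma}\label{standard}
\begin{enumerate}
\item Let $S=K[G_1,\dots,G_B]\subset R$, where the $G_i$ are a regular sequence of forms. Then $R$ is free over $S$. If $J\subset S$ is a proper homogeneous ideal generated in degrees at most $D$, then $\pd(R/JR)\le B$ and $\reg(JR)\le(2D)^{2^B}$.
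\item Let $I$ be generated by $n$ polynomials of degree at most $2$, not necessarily homogeneous. If $m$ of the variables annihilate a nonzero element of $R/I$, then $\PD(n,2)\geq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Freeness is standard, and it gives the bound on $\pd$. As in \cite[Section 7]{CLM}, the free extension $S\to K[z_1,\dots,z_B]$ with $G_i\mapsto z_i^{\deg G_i}$ preserves graded Betti numbers. In $B\geq2$ variables, an ideal generated in degrees at most $D$ has regularity at most $(2D)^{2^{B-2}}$ \cite[Corollary 2.6]{CS}. The case $B\le1$ is trivial.

(ii) Some associated prime of $R/I$ has height at least $m$, so $\pd(R/I)\geq m$. Homogenize the generators with a new variable $t$. Inverting $t$ in the resulting quotient gives $(R/I)[t^{\pm1}]$, and localization does not increase projective dimension.
\end{proof}

\section{Reduction steps}

In this section $K$ is algebraically closed, of any characteristic. The first lemma is a variant of a result of \cite{KLP}; see also \cite{BL}.

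\begin{lemma}\label{taylor}
A form $F$ of degree $e\geq2$ lies in a subalgebra generated by at most $e(\rho(F)+1)$ forms of degree less than $e$.
\end{lemma}

\begin{proof}
The zero set of $(F,\DD F)$ has a component $Y$ of codimension $c\le\rho(F)+1$. Let $y$ be a smooth point of $Y$. In the completed local ring $K[[v]]$, where $x=y+v$, the ideal of $Y$ is generated by part $u_1,\dots,u_c$ of a regular system of parameters. Write $F=\sum a_iu_i$. The differential $dF$ vanishes along $Y$ and the $du_i$ are independent, so each $a_i$ lies in $(u_1,\dots,u_c)$. Thus $F(y+v)=\sum a_{ij}u_iu_j$.

The component of degree $e$ of the left side is $F(v)$. Hence $F$ lies in the ideal generated by the components of the $u_i$ of degrees $1,\dots,\lfloor e/2\rfloor$. So $F$ is a sum of at most $ec/2$ products of two forms of lower degree.
\end{proof}

\begin{lemma}\label{incidence}
Let $f_1,\dots,f_s$ be forms of nondecreasing positive degrees that are not a regular sequence. Then there are an index $i$ and a form $F=f_i+\sum_{l<i}\lambda_lf_l$, with $\lambda_l\in K$ and $\lambda_l=0$ unless $\deg f_l=\deg f_i$, such that
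\[
\het(\DD F,f_1,\dots,f_s)\le s+i-2 .
\]
\end{lemma}

\begin{proof}
The zero set of the $f_l$ has a component $X$ of codimension at most $s-1$. At a smooth point of $X$ the $df_l$ lie in the conormal space, so they are dependent. Let $i$ be least such that $df_1,\dots,df_i$ are dependent at a general point of $X$. On a dense open subset of $X$ we have $df_i+\sum_{l<i}\lambda_l\,df_l=0$, with regular functions $\lambda_l$.

A nonempty fiber of $(\lambda_1,\dots,\lambda_{i-1})$ has codimension at most $s+i-2$ in $\mathbb A^N$. Let $\tilde F=f_i+\sum\lambda_lf_l$, with the constant values taken on that fiber. Then the ideal $J$ generated by the $f_l$ and the partial derivatives of $\tilde F$ has height at most $s+i-2$. Let $F$ be the component of $\tilde F$ of degree $\deg f_i$. The ideal of top-degree forms of elements of $J$ has the same height as $J$, and it contains $\DD F$ and all the $f_l$.
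\end{proof}

\begin{definition}
A graded space $V$ is \emph{robust} if $\rho(F)\geq2\dim V$ for every nonzero form $F\in V$. We put $\Phi_2(s)=5^ss$, and $\Phi_e(s)=E_{e-1}(6s)$ for $e\geq3$.
\end{definition}

By Lemma \ref{incidence}, a homogeneous basis of a robust space is a regular sequence. Note that $\Phi_2(s)\le E_1(6s)$.

\begin{proposition}\label{robust}
Let $e\geq2$, and let $V$ be a graded space of degree at most $e$ and dimension at most $s$. Then $V\subset K[W]$ for a robust space $W$ of degree at most $e$ and dimension at most $\Phi_e(s)$.
\end{proposition}

\begin{proof}
If $V$ is not robust, it has a basis element $F$ of some degree $i\geq2$ with $\rho(F)<2\dim V$. By Lemma \ref{taylor} we may replace $F$ by at most $2i\dim V$ forms of lower degree. Call this a step of degree $i$. It multiplies the dimension by at most $2i+1$. It lowers $\dim V_i$ and does not affect higher degrees, so the process ends, at a robust space.

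We show by induction on $e$ that a sequence of steps of degree at most $e$, applied to any space of dimension at most $s$, ends in dimension at most $\Phi_e(s)$. At most $s$ of the steps have degree $e$. This settles $e=2$.

Let $e\geq3$. Put $C=6(2e+1)$, $s_0=s$ and $s_{i+1}=E_{e-2}(Cs_i)$. The steps of degree $e$ divide the sequence into at most $s+1$ runs of steps of lower degree. By induction the final dimension is at most $s_{s+1}$. By \eqref{double}, $2Cs_{i+1}\le E_{e-2}(2Cs_i)$. Also
\[
2Cs_0\le2^{s-1}\,2^{e+13}\le E_{e-1}(s+3).
\]
Therefore $s_{s+1}\le E_{e-1}(2s+4)\le\Phi_e(s)$.
\end{proof}

\section{Upper bound of $\PD(n,d)$ in terms of Knuth arrows}

Proposition \ref{robust} already needs only $d-1$ arrows. In this section we replace its argument $6n$ by $n+3$. We keep $K$ algebraically closed and fix $d\geq3$. Define
\[
m_0=0,\qquad c_j=2m_{j-1}+1,\qquad m_j=\Phi_{d-1}(jdc_j)\qquad(j\geq1).
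\]
The sequence $m_j$ is strictly increasing.

\begin{lemma}\label{flag}
Let $0\le j\le n$, and let $f_{j+1},\dots,f_n$ be forms of degree $d$ such that
\[
\rho\Bigl(f_i+\sum_{j<l<i}\lambda_lf_l\Bigr)\geq c_i\qquad\text{for all }i>j\text{ and all }\lambda_l\in K.
\]
Let $W$ be a robust space of degree less than $d$ and dimension $m\le m_j$. Then a homogeneous basis of $W$, followed by $f_{j+1},\dots,f_n$, is a regular sequence.
\end{lemma}

\begin{proof}
We use descending induction on $j$, the case $j=n$ being clear. Let $j<n$. We first claim that, for $j<i\le n$ and any form $F$ of degree at most $d$,
\begin{equation}\label{proper}
\het(\DD F,f_{i+1},\dots,f_n)\geq c+n-i\qquad\text{whenever }0\le c\le\min\{\rho(F),c_i\}.
\end{equation}
We may assume that $\DD F$ generates a proper ideal. Choose a regular sequence $g_1,\dots,g_c$ in $\DD F$. By Proposition \ref{robust}, it lies in $K[W']$ for a robust space $W'$ of degree less than $d$ and dimension at most $\Phi_{d-1}(c_i)\le m_i$. By induction, $R$ is free over the polynomial ring $K[W'][f_{i+1},\dots,f_n]$. Hence $g_1,\dots,g_c,f_{i+1},\dots,f_n$ is a regular sequence, which proves \eqref{proper}.

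Suppose that the lemma fails. Order the basis of $W$ by degree, and apply Lemma \ref{incidence} with $s=m+n-j$ to obtain a form $F$.

If $F\in W$, the height in Lemma \ref{incidence} is at most $s+m-2=2m+n-j-2$. This contradicts \eqref{proper} with $i=j+1$ and $c=2m$.

Otherwise $F=f_i+\sum_{j<l<i}\lambda_lf_l$ for some $i>j$, and the height is at most $s+(m+i-j)-2$. Then \eqref{proper} with $c=c_i$ gives $c_i\le2m+2(i-j)-2$. But $c_i=2m_{i-1}+1\geq2m_j+2(i-j)-1$.
\end{proof}

\begin{proposition}\label{subalgebra}
A graded space $V$ of dimension at most $n$ and degree at most $d$ lies in a subalgebra generated by a regular sequence of $B$ forms of degree at most $d$, where $2B+d\le E_{d-1}(n+3)$.
\end{proposition}

\begin{proof}
We may assume $\dim V=n\geq1$. Choose a homogeneous basis $f_1,\dots,f_a$ of the part of degree less than $d$. For $i>a$, choose $f_i\in V_d$ outside the span of its predecessors, with $\rho(f_i)$ as small as possible. Then $\rho(f_{a+1})\le\dots\le\rho(f_n)$.

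Let $j\geq0$ be the largest index such that $j\le a$ or $\rho(f_j)<c_j$. By Lemma \ref{taylor}, $f_1,\dots,f_j$ lie in a subalgebra generated by at most $jdc_j$ forms of degree less than $d$. So they lie in $K[W]$ for a robust space $W$ of degree less than $d$ and dimension at most $m_j$. The forms $f_{j+1},\dots,f_n$ satisfy the hypothesis of Lemma \ref{flag}. Thus we can take $B\le m_j+n-j\le m_n$.

To estimate $m_n$, put $y_j=6jdc_j\geq18$. Then $m_j\le E_{d-2}(y_j)$ and $y_{j+1}\le6y_jm_j$. By \eqref{double},
\[
2y_{j+1}\le12y_jE_{d-2}(y_j)\le E_{d-2}(2y_j).
\]
For $d\geq4$ we have $2y_1=12d\le E_{d-2}(4)=E_{d-1}(3)$. For $d=3$ we have $m_1=375$ and $2y_2=54072\le E_2(4)$. In both cases $2y_{n+1}\le E_{d-1}(n+3)$ for all $n\geq1$. Finally, $2m_n+d\le2y_{n+1}$.
\end{proof}

\begin{theorem}\label{upper}
Over any field, for $d\geq3$ and $n\geq1$,
\[
\PD(n,d)\le E_{d-1}(n+3)\qquad\text{and}\qquad\RG(n,d)\le E_{d-1}(n+5).
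\]
\end{theorem}

\begin{proof}
Field extensions preserve Betti numbers, so Proposition \ref{subalgebra} and Lemma \ref{standard}(i) apply. For the regularity, $(2d)^{2^B}\le2^{2^{B+d}}\le E_{d-1}(n+5)$.
\end{proof}

\section{Lower bound of $\PD(n,d)$ in terms of Knuth arrows}

In this section $K$ is arbitrary.

\begin{definition}
A \emph{selector of size $m$} in a $K$-algebra $A$ consists of elements $x_1,\dots,x_m$, $\varepsilon_1,\dots,\varepsilon_m$ and $s\neq0$ such that $x_i\varepsilon_j=\delta_{ij}s$. It is \emph{standard} if $A=R/I$ is graded, all these elements are homogeneous, the $x_i$ are linear, $s$ is in the socle, and $\deg s\geq m$.

Let $a_d(n)$ be the largest size of a standard selector in a ring $R/I$, where $I$ is generated by at most $n$ forms of degree exactly $d$.
\end{definition}

For a standard selector the $x_i$ are linearly independent and $R/I$ has depth zero. Hence $\pd(R/I)=N\geq m$ and $\reg(R/I)\geq\deg s\geq m$. It follows that
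\[
\PD(n,d),\ \RG(n,d)\geq a_d(n).
\]

Here is the basic example. In a polynomial ring modulo powers of all its variables, let $s$ be the socle monomial. Any distinct nonzero monomials $x_i$ of equal degree form a selector, with $\varepsilon_i=s/x_i$. In particular, $a_d(n)\geq n$ for $d\geq2$.

\begin{lemma}\label{compress}
Let $A$ have a selector of size $m$. Let $B$ be a $K$-algebra, and let $J\subset B$ be generated by elements $g_{\alpha i}$, for $1\le\alpha\le r$ and $1\le i\le m$. Put
\[
C=(A\otimes_KB)\Big/\Bigl(\sum_ix_ig_{\alpha i}:1\le\alpha\le r\Bigr).
\]
Then multiplication by $s$ is a split injection of $B$-modules $B/J\to C$. If $(z_i,\varepsilon_i',s')$ is a selector in $B/J$, then $(z_i,s\varepsilon_i',ss')$ is a selector in $C$. If $s$ and $s'$ are socle elements, then so is $ss'$.
\end{lemma}

\begin{proof}
Multiplying the $\alpha$-th relation by $\varepsilon_j$ gives $sg_{\alpha j}=0$, so the map is well defined. Choose a linear functional $\lambda$ on $A$ with $\lambda(s)=1$. Then $\lambda\otimes1$ sends the ideal of relations into $J$, and induces a retraction. The other assertions follow.
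\end{proof}

In the graded case the lemma gives, for $d\geq2$,
\begin{equation}\label{ackermann}
a_{d+1}(n+r)\geq a_d\bigl(r\,a_{d+1}(n)\bigr).
\end{equation}
To start this recursion we need an exponential bound for quadrics.

\begin{proposition}\label{quadrics}
For $n,r\geq2$ we have $a_2(n+2r)\geq r\,a_2(n)-1$. Consequently $a_2(n)\geq2^{n/4}+1$ for $n\geq3$, and $a_2(16)\geq33$.
\end{proposition}

\begin{proof}
Let $A$ be defined by $n$ quadrics and have a standard selector of size $m\geq2$. Put $M=rm-1$. Take new variables $b,t,h_1,\dots,h_r,z_1,\dots,z_M$, and set $z_0=z_{M+1}=0$. Let
\[
Q_\alpha=\sum_{j=1}^mx_jz_{(\alpha-1)m+j-1},\qquad Q'_\alpha=\sum_{j=1}^mx_jz_{(\alpha-1)m+j}.
\]
Let $C$ be the quotient of $A[b,t,h,z]$ by the $2r$ quadrics $th_\alpha-Q_\alpha$ and $bh_\alpha-Q'_\alpha$. In $C$ we have $bQ_\alpha=tQ'_\alpha$. Multiplying by the $\varepsilon_j$ gives
\begin{equation}\label{zigzag}
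s\,(bz_i-tz_{i+1})=0\qquad(0\le i\le M).
\end{equation}

Put $\varepsilon'_j=s\,b^{M-j}t^{j-1}$ for $1\le j\le M$, and $s'=s\,z_1b^{M-1}$. By \eqref{zigzag},
\[
sz_it^i=0,\qquad sz_ib^{M+1-i}=0,\qquad sz_it^{i-1}=sz_1b^{i-1}.
\]
Hence $z_i\varepsilon'_j=\delta_{ij}s'$. The element $s'$ is killed by $b$, $t$ and the variables of $A$. It is killed by $z_i$, since $z_is'=z_jz_i\varepsilon'_j=0$ for $j\neq i$. It is killed by $h_\alpha$, since $sbh_\alpha=sQ'_\alpha=0$. Also $\deg s'\geq M$.

It remains to show that $s'\neq0$. Give the $z_i$ and $h_\alpha$ degree one, and all other variables degree zero. If $s'=0$, then
\[
sz_1b^{M-1}=\sum_\alpha\bigl(p_\alpha(th_\alpha-Q_\alpha)+p'_\alpha(bh_\alpha-Q'_\alpha)\bigr)
\]
with $p_\alpha,p'_\alpha\in A[b,t]$. The coefficient of $h_\alpha$ gives $p_\alpha t+p'_\alpha b=0$. So $p_\alpha=-bv_\alpha$ and $p'_\alpha=tv_\alpha$ for some $v_\alpha\in A[b,t]$, and the right side is $\sum v_\alpha(bQ_\alpha-tQ'_\alpha)$. Apply a functional on $A$ that sends $s$ to $1$. We find that $z_1b^{M-1}$ is a $K[b,t]$-linear combination of the $bz_i-tz_{i+1}$. But the $K[b,t]$-linear map to $K[b,t]/(b^M,t^M)$ given by $z_i\mapsto b^{i-1}t^{M-i}$ kills all of these, and sends $z_1b^{M-1}$ to $(bt)^{M-1}\neq0$.

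This proves the recursion. With $r=2$ it reads $a_2(n+4)-1\geq2(a_2(n)-1)$, and $n\geq2^{n/4}+1$ for $3\le n\le6$. Finally, $a_2(12)\geq3\cdot6-1$ and $a_2(16)\geq2\cdot17-1$.
\end{proof}

\begin{theorem}\label{lower}
For $d\geq3$ and $n\geq8$ we have $a_d(n)\geq8E_{d-1}(n-6)$. For $d\geq10$ and $n\geq3$ we have $a_d(n)\geq8E_{d-1}(n-1)$.
\end{theorem}

\begin{proof}
We induct on $d$. For $t\geq4$ we have $a_{d-1}(8t)\geq8E_{d-2}(t)$. This follows from Proposition \ref{quadrics} if $d=3$, and from the induction hypothesis if $d\geq4$. By \eqref{ackermann} with $r=1$, we get for $k\geq2$
\[
a_d(n)\geq8E_{d-1}(k)\quad\Longrightarrow\quad a_d(n+1)\geq8E_{d-1}(k+1).
\]
Since $8E_{d-1}(2)=32$, it suffices to show that $a_d(8)\geq32$, and that $a_d(3)\geq32$ if $d\geq10$.

By \eqref{ackermann} with $n=r=4$, we have $a_d(8)\geq a_{d-1}(16)\geq32$. For $d\geq10$, apply Lemma \ref{compress} to the selector formed by the eight monomials of degree $7$ in $K[x,y]/(x^d,y^d)$. This gives $a_d(3)\geq a_{d-7}(8)\geq32$.
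\end{proof}

The cases $n=6,7$ of Theorem \ref{A} follow from $a_d(n)\geq n$, so Theorem \ref{A} is proved.

\section{Quadrics in characteristic zero}

In this section we show that the base $2$ in the upper bound of \cite{AH2} is optimal. We use a tower in which each new quadric doubles the number of variables. The auxiliary equations needed to control the tower will be compressed to logarithmically many. By Lemma \ref{standard}(ii), the equations need not be homogeneous.

\subsection{Compressing circuits}

For an ideal $J\subset K[y]$, let $\cost(J)$ be the least $c$ with the following property: $K[y]/J$ is a direct summand, as a $K[y]$-module, of a quotient of some polynomial ring $K[y,y']$ by $c$ polynomials of degree at most $2$.

Two rules follow from the definition. Adjoining new variables and $c$ equations of degree at most $2$ raises the cost by at most $c$. And if $K[y]/J$ is a $K[y]$-summand of $K[y,z]/J'$, then $\cost(J)\le\cost(J')$.

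\begin{lemma}\label{circuit}
Let $J\subset K[y]$ be generated by $\ell_i\ell'_i-\ell''_i$ for $1\le i\le2^r$, where $r\geq1$ and all $\ell_i,\ell'_i,\ell''_i$ have degree at most $1$. Then $\cost(J)\le24r+4$.
\end{lemma}

\begin{proof}
Let $\Lambda=K[c_1,\dots,c_{4r}]/(c_1^2,\dots,c_{4r}^2)$. Introduce a variable $z_\mu$ for each squarefree monomial $\mu\neq1$ in the $c_a$, and put $z_1=1$. For each such $\mu$ choose a factor $c_a$, and let $g_\mu=z_\mu-c_az_{\mu/c_a}$. Then $\Lambda=K[c,z]/J_0$, where $J_0$ is generated by the $c_a^2$ and the $g_\mu$.

By Proposition \ref{quadrics}, some ring defined by $16r$ quadrics has a standard selector $(x_\mu)$ indexed by these monomials. We can write $\sum x_\mu g_\mu=Q_0-\sum_ac_aQ_a$, where $Q_0$ and the $Q_a$ have degree at most $2$. With new variables $h_a$, this one equation is equivalent to the $4r+1$ equations $h_a-Q_a$ and $Q_0-\sum c_ah_a$. Lemma \ref{compress} now gives $\cost(J_0)\le24r+1$.

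Choose $2^r$ distinct squarefree monomials $\mu_i$ of degree $r$ in $c_1,\dots,c_{2r}$, and likewise $\mu'_j$ in $c_{2r+1},\dots,c_{4r}$. The products $\mu_i\mu'_j$ form a selector in $\Lambda$. Adjoin the variables $y$, two variables $h,h'$, and variables $y_{ij}$ for $i\neq j$. Put $y_{ii}=\ell''_i$, and impose the three equations
\[
h=\sum_iz_{\mu_i}\ell_i,\qquad h'=\sum_jz_{\mu'_j}\ell'_j,\qquad hh'=\sum_{i,j}z_{\mu_i\mu'_j}\,y_{ij}.
\]
The result is $\Lambda[y,y_{ij}]$ modulo $\sum\mu_i\mu'_j(\ell_i\ell'_j-y_{ij})$. By Lemma \ref{compress}, it has the summand $K[y,y_{ij}]/(\ell_i\ell'_j-y_{ij})=K[y]/J$.
\end{proof}

\subsection{A doubling tower}

For the rest of this section, $K$ has characteristic zero. Let $\uu_0,\uu_1,\dots$ be vectors, each consisting of $v$ variables. Put
\[
S_j=K[\uu_i:i<2^j],\qquad q_j=\sum_{i<2^{j-1}}\uu_i\cdot\uu_{i+2^{j-1}}.
\]
All constants in this subsection are independent of $v$.

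A $K$-linear endomorphism $\phi$ of a polynomial ring is uniquely a possibly infinite sum of \emph{terms} $c\,x^\alpha\partial^\beta$. Such a term has \emph{order} $|\beta|$, \emph{degree} $|\alpha|-|\beta|$ and \emph{length} $|\alpha|+|\beta|$. Given integer weights $\nu$ on the variables, its \emph{weight} is $\nu\cdot(\alpha-\beta)$, and we call it \emph{good} if its order is at most its weight. We say that $\phi$ \emph{commutes with $f$ to length $D$} if $[\phi,f]$ has no term of length at most $D$.

\begin{lemma}\label{weights}
For each $j\geq0$ there are integers $\nu_j(i)$ for $i<2^j$, and $D_j(a)$ for $a\geq0$, with the following properties. Give the entries of $\uu_i$ the weight $\nu_j(i)$. Then $q_1,\dots,q_j$ are homogeneous for these weights. If an endomorphism $\phi$ of $S_j$ commutes to length $D_j(a)$ with $q_1,\dots,q_j$ and the entries of $\uu_0$, then all its terms of length at most $a$ are good.
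\end{lemma}

\begin{proof}
For $j=0$ take $\nu_0=0$ and $D_0(a)=a$. Assume the lemma for $j$. Write $u_l$ for the individual variables of $S_j$, and $w_l$ for the new ones, so that $q:=q_{j+1}=\sum u_lw_l$. Let $\nu_l$ be the weight of $u_l$, and let $C=1+\max|\nu_l|$. Define the new weights $\nu'=\nu_{j+1}$ by
\[
\nu'(u_l)=C+\nu_l,\qquad\nu'(w_l)=C-1-\nu_l .
\]
Then $q_1,\dots,q_{j+1}$ are homogeneous.

\emph{Step 1: an inequality for symbols.} We represent the operator $\partial_u^\gamma u^\alpha w^\beta\partial_w^\tau$, with its factors in this order, by the commutative monomial $\mu=\xi^\gamma u^\alpha w^\beta\eta^\tau$. A direct computation shows that $[\,\cdot\,,q]$ then corresponds to the derivation
\[
\delta=\sum_l\bigl(u_l\,\partial/\partial\eta_l+w_l\,\partial/\partial\xi_l\bigr).
\]
It preserves length. It is the raising operator for the action of $SL_2$ in which each $\langle u_l,\eta_l\rangle$ and each $\langle w_l,\xi_l\rangle$ is a standard representation. The Cartan element acts by the degree. Put
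\[
\ell(\mu)=\nu\cdot(\alpha-\gamma)-|\gamma| .
\]
We claim: if $\sigma$ is a symbol of degree $e$ with $\delta\sigma=0$, and $\ell\geq0$ on all its monomials, then all its monomials are good for $\nu'$.

Indeed, a nonzero such $\sigma$ is a highest weight vector, so $e\geq0$. The Weyl element, which up to sign exchanges $u_l\leftrightarrow\eta_l$ and $w_l\leftrightarrow\xi_l$, takes $\sigma$ to a multiple of $(\delta^-)^e\sigma$, where $\delta^-$ is the lowering operator. Each application of $\delta^-$ replaces one $u_l$ by $\eta_l$ or one $w_l$ by $\xi_l$, and so lowers $\ell$ by at most $C$. Evaluating $\ell$ on the image of a monomial $\mu$ of $\sigma$ under the Weyl element, we get
\[
\nu\cdot(\tau-\beta)-|\beta|\geq-Ce .
\]
Adding $\ell(\mu)\geq0$ and rearranging gives
\[
|\gamma|+|\tau|\le\nu\cdot(\alpha-\gamma)-\nu\cdot(\beta-\tau)-(|\beta|-|\tau|)+Ce .
\]
The right side is the $\nu'$-weight of $\mu$. This proves the claim.

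\emph{Step 2: truncation.} Suppose that $\phi$ commutes to length $D$ with $q_1,\dots,q_{j+1}$ and $\uu_0$, and has a term of length at most $a$ that is not good. We may discard all terms whose degree or $\nu'$-weight differs from that of this term. Write
\[
\phi=\sum P_{\beta\tau}\,w^\beta\partial_w^\tau,
\]
where the $P_{\beta\tau}$ are endomorphisms of $S_j$. The length of a term splits as its $u$-length plus its $w$-length $|\beta|+|\tau|$.

If $|\beta|+|\tau|\le b$, then $P_{\beta\tau}$ has a single degree and a single $\nu$-weight, both bounded in terms of $a,b,j$. So its good terms have length at most a number $r(b)$ that depends only on $a,b,j$. We take $r$ nondecreasing and at least $a$. Now fix
\[
b=a+r(a)+1,\qquad D=b+\max\{r(b),\,D_j(r(b)+2)\}.
\]
For $|\beta|+|\tau|\le b$, the operator $P_{\beta\tau}$ commutes with $q_1,\dots,q_j$ and $\uu_0$ to length $D-b$. By induction, its terms of length at most $r(b)+2$ are good for $\nu$. In particular, it has no terms of length $r(b)+1$ or $r(b)+2$.

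Let $\psi$ be the sum of the terms of $\phi$ of $w$-length at most $b$ and $u$-length at most $r(b)$. Taking the commutator with $q$ changes each of the two lengths by one. So a term of $[\psi,q]$ of $w$-length less than $b$ cannot cancel against a term of $[\phi-\psi,q]$, and it would have length at most $D$. Hence there is no such term.

Let $\sigma$ be the symbol of $\psi$. Reordering factors preserves weight and degree, and does not raise order or length. Thus $\ell\geq0$ on the monomials of $\sigma$. For each $t<b$, the part of $\sigma$ of length $t$ is killed by $\delta$. By Step 1, all monomials of $\sigma$ of length less than $b$ are good. These include all monomials of $w$-length at most $a$, because their $u$-length is at most $r(a)$. Reordering back, all terms of $\psi$ of $w$-length at most $a$ are good. This is a contradiction, so we may take $D_{j+1}(a)=D$.
\end{proof}

Fix $k\geq2$. Let $S=S_k$, with homogeneous maximal ideal $\mm$, and put
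\[
q'=\sum_{i<2^{k-1}}i\,\uu_i\cdot\uu_{i+2^{k-1}},\qquad T=K[\uu_0,q_1,\dots,q_k,q']\subset S.
\]
We call the entries of the $\uu_i$ with $i<2^{k-1}$ the \emph{low} variables. The $S$-module $M=\Hom_K(S/\mm^{D+1},K)$ has a basis $\langle x^\alpha\rangle$ dual to the monomials of degree at most $D$.

\begin{proposition}\label{tower}
There is $D\geq1$, depending only on $k$, such that for all low variables $x,x'$
\[
\langle x'\rangle\otimes x=\delta_{xx'}\,\langle1\rangle\otimes1\qquad\text{in }M\otimes_TS .
\]
\end{proposition}

\begin{proof}
The dual space of $M\otimes_TS$ is $\Hom_T(S,S/\mm^{D+1})$. Lift an element of it to a $K$-linear map $\phi\colon S\to S$. For $f\in T$, the image of $[\phi,f]$ lies in $\mm^{D+1}$, so $\phi$ commutes with $f$ to length $D$. We must show that the coefficient of $x'$ in $\phi(x)$ is $\delta_{xx'}$ times the constant term of $\phi(1)$. Equivalently, $\phi$ has no term $x'\partial_x$.

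Let $\nu=\nu_k$, $a=4\max|\nu|+2$ and $D=\max\{a,D_k(a)\}$. Suppose that $x'\partial_x$ occurs, and let $\omega$ be its weight. By Lemma \ref{weights}, $\omega\geq1$. The same lemma shows that a term of $\phi$ of degree $0$, weight $\omega$ and length at most $2\omega+2$ has length at most $2\omega$. Let $\psi$ be the sum of these terms.

The quadrics $q_k$ and $q'$ are homogeneous for $\nu$. The commutator with a quadric preserves length or lowers it by $2$. Because of the gap in lengths, we get $[\psi,q_k]=[\psi,q']=0$ exactly.

Write $q_k=\sum u_lw_l$, where the $u_l$ are the low variables, and put $\Delta=\sum\partial_{u_l}\partial_{w_l}$. The operators $q_k$ and $\Delta$ generate a copy of $\mathfrak{sl}_2$. It acts locally finitely on the Weyl algebra by commutators, and its Cartan element acts by the degree. Since $\psi$ has degree $0$ and commutes with $q_k$, it commutes with $\Delta$. So it commutes with
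\[
[\Delta,q']=\sum_li(l)\,(u_l\partial_{u_l}+w_l\partial_{w_l}+1),
\]
where $u_l$ is an entry of $\uu_{i(l)}$. This forces $x$ and $x'$ to be entries of the same $\uu_i$. Then $\omega=0$, a contradiction.
\end{proof}

\subsection{Chaining the towers}

\begin{theorem}\label{base2}
In characteristic zero, $\PD(n,2)=2^{(1+o(1))n}$.
\end{theorem}

\begin{proof}
The upper bound is \cite[Theorem 1.11]{AH2}. For the lower bound, fix $k\geq2$ and $D$ as in Proposition \ref{tower}, and let $B$ be large.

\emph{The blocks.} For $0\le b\le B$, take a copy $S^{(b)}\supset T^{(b)}$ of $S\supset T$ with $v=2^{b(k-1)}$. Index its variables $x^{(b)}_\iota$ by the binary strings $\iota$ of length $L_b=k+b(k-1)$. The first $k$ digits give the index $i$ of the vector $\uu_i$, so the low variables are those whose string begins with $0$. They are as many as the entries of $\uu_0^{(b+1)}$, and we join the two sets by the quadric
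\[
\lambda_b=\sum_\iota x^{(b)}_{0\iota}\,x^{(b+1)}_{0\cdots0\iota}.
\]
Let $\mathcal F$ consist of the single entry of $\uu_0^{(0)}$ and, for each $b<B$, the quadric $\lambda_b$ and the copies of $q_1,\dots,q_k,q'$ in $S^{(b)}$. Thus $|\mathcal F|=B(k+2)+1$.

\emph{The auxiliary rings.} For $b<B$, let $\Gamma_b$ be the polynomial ring in variables $c_{t,a,0},c_{t,a,1}$, for $1\le t\le D$ and $1\le a\le L_b$, modulo their squares. Put
\[
p_{t,\iota}=\prod_ac_{t,a,\iota_a},\qquad s_t=\prod_ac_{t,a,0}c_{t,a,1},\qquad\varepsilon_{t,\iota}=s_t/p_{t,\iota}.
\]
For each $t$ these elements form a selector. Define $p\colon S^{(b)}\to\Gamma_b$ by $p(x^{(b)}_\iota)=\sum_tp_{t,\iota}$.

Let $X_\iota$ be indeterminates, and let $\Theta_a$ be the part of $\prod_t(s_t+\sum_\iota X_\iota\varepsilon_{t,\iota})$ of degree $a$ in them. Then
\[
p(x^{(b)}_\iota)\,\Theta_a=(D-a+1)X_\iota\Theta_{a-1},
\]
where $\Theta_{-1}=0$. Define $\theta_b\langle x^\alpha\rangle$ to be $(D-|\alpha|)!/D!$ times the coefficient of $X^\alpha$ in $\Theta_{|\alpha|}$. The last formula says that $\theta_b\colon M\to\Gamma_b$ is $S^{(b)}$-linear. Moreover, $\theta_b\langle1\rangle=\prod_ts_t\neq0$.

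Put $\Gamma=\bigotimes_{b<B}\Gamma_b$, let $p$ send the variables of $S^{(B)}$ to zero, and let
\[
C=\Gamma[\text{all }x^{(b)}_\iota]\big/\bigl(F-p(F):F\in\mathcal F\bigr).
\]
The elements $\pi_b=\prod_{b'<b}\theta_{b'}\langle1\rangle$ are nonzero in $C$, because $p$ induces a retraction $C\to\Gamma$.

\emph{The annihilator of $\pi_B$.} We claim that $\pi_b(z-p(z))=0$ in $C$ for each entry $z$ of $\uu_0^{(b)}$. This holds for $b=0$. Assume it for some $b<B$. Then $\pi_b(f-p(f))=0$ for all $f\in T^{(b)}$. So $\mu\otimes f\mapsto\pi_b\theta_b(\mu)f$ is a well-defined map $M\otimes_{T^{(b)}}S^{(b)}\to C$. For low variables $x,x'$ of $S^{(b)}$, Proposition \ref{tower} and the linearity of $\theta_b$ give
\[
\pi_b\,\theta_b\langle x'\rangle\,x=\delta_{xx'}\pi_{b+1}=\pi_b\,\theta_b\langle x'\rangle\,p(x).
\]
Multiplying the relation $\lambda_b=p(\lambda_b)$ by $\pi_b\theta_b\langle x'\rangle$, for each low $x'$, proves the claim for $b+1$. In particular, $\pi_B\neq0$ is killed by the $2^{B(k-1)}$ entries of $\uu_0^{(B)}$.

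\emph{The cost.} Each quadric in $\mathcal F$ is a linear combination of at most $2^k$ sums $\sum_\iota x^{(b)}_{\alpha\iota}x^{(b')}_{\alpha'\iota}$, where $\alpha,\alpha'$ are fixed strings and $\iota$ runs over all strings of a given length. The image of such a sum under $p$ is a sum of $D^2$ terms. Each term factors, digit by digit, into $O_k(B)$ monomials and binomials of degree at most $2$. So all the $p(F)$ can be computed with $O_k(B^2)$ arithmetic operations.

Introduce a variable for each intermediate result. This presents $\Gamma$ by $O_k(B^2)$ equations of the kind in Lemma \ref{circuit}, with each $p(F)$ represented by a variable. Hence the ideal defining $C$ has cost at most $B(k+2)+O_k(\log B)$. By Lemma \ref{standard}(ii),
\[
\PD\bigl(B(k+2)+O_k(\log B),\,2\bigr)\geq2^{B(k-1)} .
\]
Therefore $\liminf_nn^{-1}\log_2\PD(n,2)\geq(k-1)/(k+2)$. Now let $k\to\infty$.
\end{proof}

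\section{Other related bounds}

In this section $K$ is arbitrary. We show that three generators already force Ackermann growth, even when two of them have fixed degree.

\begin{theorem}\label{three}
For $d\geq11$ there is an ideal $I=(x^9,y^9,f)$, with $\deg f=d$, such that $\pd(R/I)$ and $\reg(R/I)$ are at least $E_{d-9}(3)$. Consequently
\[
E_{d-9}(3)\le\PD(3,d)\le E_{d-1}(6).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{lower}, there are forms $g_0,\dots,g_8$ of degree $d-8$ whose quotient ring has a standard selector of size at least $E_{d-9}(3)$. Take new variables $x,y$, and put $f=\sum_ix^iy^{8-i}g_i$. The monomials of degree $8$ form a selector in $K[x,y]/(x^9,y^9)$, so Lemma \ref{compress} applies. The upper bound is Theorem \ref{upper}.
\end{proof}

Up to a shift, $d\mapsto E_d(3)$ is a section of Ackermann's function, and it eventually exceeds every primitive recursive function. This completes the proof of Theorem \ref{B}.

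\section{Explicit Eisenbud-Goto bounds}

In this section $K$ is algebraically closed. As in \cite{CCMPV} and \cite{CLM}, we descend a prime to a small subalgebra. To get a linear number of arrows, we use only forms of degree at most the multiplicity.

\begin{lemma}\label{colon}
Let $P$ be a nondegenerate homogeneous prime of height $h\geq1$ and multiplicity at most $e$. There are forms $f_1,\dots,f_h,g\in P$ of degree at most $e$ such that $J=(f_1,\dots,f_h)$ is a radical complete intersection, and $P$ is the only minimal prime of $J$ that contains $g$.
\end{lemma}

\begin{proof}
After a general linear change of coordinates, $R/P$ is finite over $A=K[x_{h+1},\dots,x_N]$, and the extension of fraction fields is separable of degree at most $e$ \cite[Corollary 16.18]{Eis}. For $i\le h$, let $f_i\in A[x_i]$ be the minimal polynomial of the class of $x_i$. It is homogeneous, monic, separable, and of degree at most $e$. So $R/J$ is free over $A$ and generically reduced, hence reduced.

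The minimal primes of $J$ correspond to the Galois orbits on the finite set $Z$ of zeros of $J$ over a separable closure of the fraction field of $A$. Choose a $K$-linear form $\ell$ in $x_1,\dots,x_h$ that is injective on $Z$. Let $g\in A[\ell]$ be the minimal polynomial of the class of $\ell$ in $R/P$. Among the points of $Z$, it vanishes exactly on the orbit corresponding to $P$.
\end{proof}

For the lower bound we use the following result of McCullough and Peeva \cite[Theorem 1.6]{MP}. If $I\subset R$ is minimally generated by $m\geq2$ forms of degrees $d_1,\dots,d_m$, then some standard graded polynomial ring $R'$ has a nondegenerate homogeneous prime $P$ of height $m$ and multiplicity $2\prod(d_i+1)$ with
\[
\reg(R'/P)=\reg(R/I)+2+\sum d_i,\qquad\pd(R'/P)=\pd(R/I)+m-1 .
\]

\begin{theorem}\label{primes}
Let $e\geq3$. A nondegenerate homogeneous prime $P$ of multiplicity at most $e$ satisfies
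\[
\reg(R/P),\ \pd(R/P)\le E_{e-1}(e+5)\le E_{e+1}(3).
\]
If $e\geq2400$, there is such a prime of height $3$ for which both invariants are at least $E_{\lfloor e/200\rfloor-10}(3)$.
\end{theorem}

\begin{proof}
We may assume $P\neq0$. Its height $h$ is at most $e-1$ \cite[Corollary 18.12]{Har}. Take $J$ and $g$ as in Lemma \ref{colon}. By Proposition \ref{subalgebra}, the forms $f_1,\dots,f_h,g$ lie in a subalgebra $S$ generated by a regular sequence of $B$ forms, where $2B+e\le E_{e-1}(e+3)$. If $P=J$, Lemma \ref{standard}(i) gives the bounds, so assume $P\neq J$.

Let $q\in S\setminus J$ be a form of positive degree at most $D$, where $D\geq e$. By flatness, $J:q$ is extended from $S$. The exact sequence
\[
0\to\bigl(R/(J:q)\bigr)(-\deg q)\to R/J\to R/(J,q)\to0
\]
and Lemma \ref{standard}(i) give $\reg(J:q)\le(2D)^{2^B}$.

Apply this first to $q=g$. The ideal $J:g$ is the intersection of the minimal primes of $J$ other than $P$. It is generated by forms in $S$ of degree at most $D_1=(2e)^{2^B}$. One of these generators $q$ lies outside $P$, and then $P=J:q$. Thus $P$ is extended from $S$, so $\pd(R/P)\le B$. Moreover,
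\[
\reg(P)\le(2D_1)^{2^B}\le2^{2^{2B+e}}\le E_{e-1}(e+5).
\]
Since $e+5\le E_e(3)$, the last number is at most $E_e(4)=E_{e+1}(3)$.

For the lower bound, put $d=\lfloor e/200\rfloor-1\geq11$, and let $I$ be the ideal of Theorem \ref{three}. Its three generators are minimal, since $\pd(R/I)>2$. The prime of McCullough and Peeva attached to $I$ has height $3$ and multiplicity $200(d+1)\le e$. Its regularity and projective dimension are at least $E_{d-9}(3)$.
\end{proof}

\end{document}
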